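\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\Large\bf The gel point of a system of sticky Brownian particles\\[3pt] in high dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

When the particles of a colloid stick together without fusing, they build tenuous clusters. Such a cluster is a larger target than a droplet of the same mass, so the geometry produced by past collisions governs the rate of future ones. The standard model of this feedback is diffusion-limited cluster aggregation, introduced by Meakin \cite{Me} and by Kolb, Botet and Jullien \cite{KBJ}: clusters diffuse as rigid bodies and are glued together where they meet.

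Hammond and Rezakhanlou \cite{HR} derived Smoluchowski's equations for coagulating Brownian particles whose range of interaction is prescribed. They suggested that a range growing rapidly with the mass could represent fractal polymers, whose macroscopic equations would break down at a finite gel time. Here we prescribe no relation between size and mass, and let the dynamics generate the geometry. We prove that in high dimensions the kinetic limit reaches a gel point in finite time, with the critical exponents of Flory and Stockmayer \cite{Fl,St}. Its large clusters have fractal dimension four, and we identify their scaling limit. These results hold for instantaneous sticking if the dimension $d$ is large, and for weak sticking if $d\ge11$. The number eleven cannot be lowered.

We begin with the microscopic process. Let $d\ge3$ and fix a strength $\alpha\in(0,\infty]$. Place $N$ balls of diameter $\e$ independently and uniformly in $\T^d=\R^d/\mathbb Z^d$. Balls connected by bonds form a \emph{cluster}. Clusters are translated by independent standard Brownian motions and do not rotate. Two balls in different clusters form a bond at rate $\alpha\e^{-2}$ while their centres are within distance $\e$. If $\alpha=\infty$, they do so at once, at time zero as well as later.

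A \emph{shape} is a finite family $A$ of points of $\R^d$ that is connected when points at distance at most one are joined. Shapes are taken up to relabelling and translation, and are represented with centre of mass at the origin. The number of points is the mass $m(A)$. The shapes of mass $n$ form a compact space $\cS_n$, and $\cS$ is the disjoint union of these spaces. The one-point shape is written $\bullet$. A cluster is described by its centre of mass $x$ and its shape $A$, its balls being centred at $x+\e A$. (The shape may be ambiguous if the mass exceeds $1/(2\e)$; any choice will do.) The empirical measure at time $t$ is
$$F^N_t=\frac1N\sum_{\text{clusters}}\delta_{(x,A)} .$$

The macroscopic rates come from a two-body problem. Given $A$ and $B$, associate to each pair $(a,b)\in A\times B$ a \emph{trap}, the closed unit ball centred at $a-b$. Let $Z$ be a Brownian motion with generator $\Delta$. Each trap rings at rate $\alpha$ while $Z$ is in it, according to its own clock; if $\alpha=\infty$, it rings on contact. Let $T$ be the time of the first ring. Start $Z$ uniformly on a sphere of radius $R$ that surrounds the traps, and set
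\begin{equation}\label{defK}
e_{A,B}(dz)=R^{d-2}\,\PP(T<\infty,\ Z_T\in dz),\qquad
K(A,B,dz)=\kappa^{-1}e_{A,B}(dz),
\end{equation}
where $\kappa=e_{\bullet,\bullet}(\R^d)$. These measures do not depend on $R$. When $\alpha=\infty$, $e_{A,B}$ is the equilibrium measure of the union of the traps. The total mass $K(A,B)$ is symmetric and at most $m(A)m(B)$. We take the kinetic limit $N\to\infty$ with
$$(d-2)\,\omega_d\,\kappa\,N\e^{d-2}=1,$$
where $\omega_d$ is the area of the unit sphere. Writing $A\oplus_zB$ for the shape of $A\cup(B+z)$, the limiting equation for measures $f_t$ on $\cS$ is
\begin{equation}\label{smol}
\frac d{dt}\la\phi,f_t\ra=\frac12\iiint\big[\phi(A\oplus_zB)-\phi(A)-\phi(B)\big]K(A,B,dz)f_t(dA)f_t(dB),\qquad f_0=\delta_\bullet .
\end{equation}

Let $\chi(t)=\la m^2,f_t\ra$. This is the mean mass of the cluster containing a given ball. Norris \cite{No} proved that an equation of this form, with rates bounded by the product of the masses, has a unique maximal solution for which $\chi$ is locally integrable. This solution conserves mass, and its lifetime $\zeta$ is at least the reciprocal of the initial second moment. Thus $\la m,f_t\ra=1$, and if $\zeta<\infty$ then $\chi(t)\to\infty$ as $t\uparrow\zeta$. We call $\zeta$ the \emph{gel time}.

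The limiting geometry will be Aldous's integrated super-Brownian excursion \cite{Al}. This is a random probability measure $\cI$ on $\R^d$, of compact support, obtained by running Brownian motion along the branches of the continuum random tree. Its law is specified as follows. Let $\mathcal T_k$ be the set of trees with $k\ge2$ labelled leaves and all other vertices of degree three. Given $\xi_1+\dots+\xi_k=0$ and an edge $e$, let $\xi_e$ be the sum of the $\xi_i$ over the leaves on one side of $e$. Then, with $|l|=\sum_el_e$,
\begin{equation}\label{ise}
\E\prod_{i<k}\hat\cI(\xi_i)=\sum_{\mathcal T_k}\int_{(0,\infty)^{2k-3}}|l|\,e^{-|l|^2/2}\prod_ee^{-l_e|\xi_e|^2/2}\,dl .
\end{equation}
Given $c>0$ and a shape $A$, choose $a_0\in A$ uniformly and put
$$\mu_A=\frac1{m(A)}\sum_{a\in A}\delta_{(a-a_0)/(c\,m(A)^{1/4})}.$$
Probability measures on $\R^d$ are given the weak topology. Our main result follows.

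\begin{theorem}\label{main}
There are absolute constants $\alpha_0>0$ and $d_0$ with the following property. Suppose either that $d\ge d_0$ and $\alpha\in(0,\infty]$, or that $d\ge11$ and $\alpha\le\alpha_0$. Then there are $\beta_*,w,c\in(0,\infty)$ such that:
\begin{enumerate}
\item[(i)] $\zeta<\infty$, and $\beta_*(\zeta-t)\chi(t)\to1$ as $t\uparrow\zeta$.
\item[(ii)] If $A$ has law $m^2f_t/\chi(t)$, then, as $t\uparrow\zeta$, the pair $\big(m(A)/(w\chi(t)^2),\,\mu_A\big)$ converges in law to $(Y,\cI)$. Here $Y$ is independent of $\cI$ and has density $(2\pi y)^{-1/2}e^{-y/2}$ on $(0,\infty)$.
\item[(iii)] As $t\uparrow\zeta$, $mf_t$ converges in total variation to a probability measure $mf_\zeta$. If $A$ has this law, then, as $n\to\infty$,
$$\PP\big(m(A)>n\big)\sim\Big(\frac2{\pi wn}\Big)^{1/2},$$
and the law of $\mu_A$ given $m(A)>n$ converges to that of $\cI$.
\end{enumerate}
\end{theorem}

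The second theorem links this description to the particles.

\begin{theorem}\label{kin}
Let $d\ge3$, $\alpha\in(0,\infty]$ and $t<\zeta$. For every continuous $\phi:\T^d\times\cS\to\R$ with $\phi/m$ bounded,
$$\lim_{N\to\infty}\E\,\big|\la\phi,F^N_t-dx\otimes f_t\ra\big|=0 .$$
Under the hypotheses of Theorem \ref{main}, this holds also at $t=\zeta$.
\end{theorem}

The balls are exchangeable and $\la m^2,F^N_t\ra$ is nondecreasing in $t$, so the next statement is immediate.

\begin{cor}
Under the hypotheses of Theorem \ref{main}, the shape at time $\zeta$ of the cluster containing a given ball converges in law, as $N\to\infty$, to the shape described in {\rm(iii)}. For every $t\ge\zeta$, $\la m^2,F^N_t\ra\to\infty$ in probability.
\end{cor}

The restriction on the dimension is necessary.

\begin{prop}\label{sharp}
If $3\le d\le10$, there is no $\alpha\in(0,\infty]$ for which {\rm(i)} and {\rm(ii)} both hold.
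\end{prop}

\noindent{\bf Remarks.}
\begin{itemize}
\item The gel point is an effect of geometry. If merged clusters were reshaped into balls of the same volume, the rates would be at most $C(m(A)+m(B))$, and $\chi$ would grow at most exponentially in every dimension. Rigid clusters obey the same bound when $d=3$, since their traps lie in a ball of radius $m(A)+m(B)$. In that dimension $\zeta=\infty$, and Theorem \ref{kin} holds for all times.
\item As in \cite{Fl,St}, the gel point is defined by the divergence of $\chi$. We do not determine the evolution after time $\zeta$. In particular, we do not prove that finite clusters then carry less than the whole mass.
\item We have not computed $\alpha_0$ and $d_0$. The proof of Theorem \ref{main} uses the fact that all clusters diffuse at the same rate.
\end{itemize}

We end with some earlier work. Kinetic limits for Brownian particles of prescribed form were obtained in \cite{LN,Sz,HR}; see also \cite{No2}. Equation (\ref{smol}) belongs to the class introduced by Norris \cite{No} to allow for the internal structure of clusters. For the lattice cluster model at fixed density, \cite{BPS} gives growth rates in one dimension, and \cite{BPSS} studies finite-time blow-up in $\mathbb Z^d$. The idea that clusters become transparent to one another in high dimensions is found in the physics literature, notably in Ball and Witten \cite{BW}. We know of no earlier proof of it, nor of an earlier determination of the cluster dimension for any $d\ge2$.

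The mass profile in (ii) is that of the multiplicative kernel \cite{MP}. The inequality $\chi'\ge c\chi^2$ behind (i) is the analogue of the one that Aizenman and Newman \cite{AN} obtained for percolation from the triangle condition. The limit $\cI$ was identified by its moments for lattice trees in \cite{DS}; see \cite{HS} for percolation. Those two papers use the lace expansion, which we do not. Our comparison of the pair correlation with a random walk is in the spirit of Duminil-Copin and Panis \cite{DP}.

Section \ref{sketch} outlines the argument and the plan of the paper.

\section{A sketch of the proof}\label{sketch}

This section is informal. In integrals over two shapes we write $m,m'$ for their masses and abbreviate $f_t(dA)f_t(dB)$ to $ff$. By (\ref{smol}),
\begin{equation}\label{beta}
\chi'=\beta\chi^2,\qquad\text{where}\quad\beta(t)=\frac1{\chi^2}\iint K(A,B)\,mm'\,ff\le1 .
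\end{equation}
If traps did not screen each other, we would have $K=mm'$ and $\beta=1$. The first task is to keep $\beta$ away from zero. The difficulty is circular. Screening is weak if clusters are tenuous, but we know them to be tenuous only while screening is weak. Moreover, a fixed relative error in the rates, however small, accumulates to a power of $\chi$ as $t\uparrow\zeta$.

We escape this by differentiating once more. If a cluster is cut into two parts, its rate of collision with a third cluster is the sum of their rates, less a defect. This gives an exact identity
$$\chi^2\beta'=(\text{a square})-S,$$
where $S$ is an average of the defect. The square records that stickier clusters grow faster, and its sign is favourable. Since $dt$ is comparable to $d\chi/\chi^2$, it suffices to bound $S$ by a small multiple of $\chi^p$ for some $p<3$. We can therefore afford to lose small powers of $\chi$.

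Up to such losses, clusters have mass $\chi^2$ and radius $\chi^{1/2}$. For $d<12$ this makes $S$ of order $\chi^{3-(d-10)/2}$, which is why $d$ must exceed ten. In Section \ref{transp} we prove the required bound by a continuity argument. We then show that $K(A,B,dz)$ approaches $\beta_*\sum_{a,b}\delta_{a-b}$ at a polynomial rate: on the scale of large clusters, every pair of balls is equally likely to form the next bond.

This closes the equations for the moments in the limit. In Section \ref{scal} we solve them by a sum over trees and finish the proof of Theorem \ref{main}. In Section \ref{deriv} we prove Theorem \ref{kin}. Since the total mass is fixed, it is enough to show that the particle system has at least as many small clusters as (\ref{smol}) predicts. The facts about Brownian motion used along the way, and Proposition \ref{sharp}, are proved in Section \ref{pot}.

\section{Establishing transparency}\label{transp}

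Put $M_k=\la m^k,f_t\ra$. Testing (\ref{smol}) with $m^k\one\{m\le n\}$ and applying Gronwall's inequality shows that every $M_k$ is locally bounded on $[0,\zeta)$. Hence $f_t$ is continuously differentiable in total variation with any polynomial weight, which justifies the differentiations below. By uniqueness, $f_t$ is invariant under orthogonal maps.

Let $\hat A(\xi)=\sum_{a\in A}e^{i\xi\cdot a}$. The aim of this section is the following statement.

\begin{prop}\label{trans}
Under the hypotheses of Theorem \ref{main}, $\zeta<\infty$, and $|\beta-\beta_*|\le C\chi^{-1/3}$ for some $\beta_*>0$. Moreover, setting
$$u_\xi(A,B)=\int e^{i\xi\cdot z}K(A,B,dz)-\beta_*\hat A(\xi)\hat B(-\xi),\qquad E_\xi(t)=\iint|u_\xi|\,mm'\,ff,$$
we have $E_\xi\le C\chi^{2-1/15}$ whenever $|\xi|\le\chi^{-1/3}$.
\end{prop}

Part (i) of Theorem \ref{main} follows from this, because $1/\chi(t)=\int_t^\zeta\beta$.

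\subsection{Lemmas bounding the pair correlations}

Definition (\ref{defK}) makes sense for arbitrary finite families of points. Let $\sigma=K(\bullet,\bullet,\cdot)$, an isotropic probability measure on the closed unit ball. Let $q(x)$ be the probability that a single trap at the origin ever rings when $Z_0=x$. Write $[x]=\max\{1,|x|\}$ and $\cN_j(\mu)=\int[x]^{-j}\mu(dx)$. The first two lemmas are proved in Section \ref{pot}.

\begin{lemma}\label{kernel}
\begin{enumerate}
\item[(a)] $K(A,B,\cdot)$ is weakly continuous in $(A,B)$, and translating $A$ translates it. Also $K(A\cup A',B,\cdot)\le K(A,B,\cdot)+K(A',B,\cdot)$, and
\begin{equation}\label{ghost}
K(A,B,\cdot)\le\sum_{a\in A,\,b\in B}\delta_{a-b}*\sigma .
\end{equation}
\item[(b)] The defect $\Lambda(A,A';B)=K(A,B)+K(A',B)-K(A\cup A',B)$ satisfies
$$0\le\Lambda(A,A';B)\le2\sum_{a\in A,\,a'\in A'}\ \sum_{b,b'\in B}(q*\sigma)(a-a'-b+b').$$
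\item[(c)] Let $d\ge11$ and $\vartheta=\sup_x[x]^9(q*\sigma*\sigma)(x)$. Then $\vartheta\le\alpha$, and $\vartheta\to0$ as $d\to\infty$, uniformly in $\alpha$. Also $\int|x|^{-2}\sigma(dx)\le2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{iso}
\begin{enumerate}
\item[(a)] If $\mu,\nu$ are isotropic finite measures, $i,j\ge0$ and $i+j\le d-2$, then $\cN_{i+j}(\mu*\nu)\le\cN_i(\mu)\cN_j(\nu)$.
\item[(b)] If $d\ge11$ and $X_1,\dots,X_n$ are independent with a common isotropic law, then $\E|X_1+\dots+X_n|^{-2}\le\frac2n\E|X_1|^{-2}$.
\end{enumerate}
\end{lemma}

For the rest of this section and the next, $d\ge11$. By Lemma \ref{kernel}(c), it suffices to prove our claims when $\vartheta$ is less than an absolute constant. Fix
$$\iota=10^{-3},\qquad L\ge10^8\ \text{ with }\ 1+4\log(2L)\le L^\iota,\qquad\eta=\frac1{2L}.$$
Let $[0,t_*)$ be the largest subinterval of $[0,\zeta)$ on which $\beta\ge1-\eta$. It is nonempty, since $\beta(0)=1$. On it, $dt\le(1+\iota)\chi^{-2}d\chi$. Taking $\chi$ as the variable, we find for any $\Phi\ge0$, $k\ge0$ and $p\ne k(1+\iota)$ that
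\begin{equation}\label{ode}
\Phi'\le k\chi\Phi+C\chi^{p+1}\qquad\text{implies}\qquad\Phi\le C'\chi^{\max\{p,\,k(1+\iota)\}},
\end{equation}
with $C'$ depending only on $C,k,p$ and $\Phi(0)$.

We use two isotropic measures on $\R^d$, of total masses $\chi$ and $M_3$:
$$g_t=\int\sum_{a,a'\in A}\delta_{a-a'}\,f_t(dA),\qquad\tilde g_t=\int m(A)\sum_{a,a'\in A}\delta_{a-a'}\,f_t(dA).$$
The sums include $a=a'$. A merger creates the differences $\pm(a-b-z)$. Hence (\ref{smol}) and (\ref{ghost}) give the inequalities between measures
\begin{equation}\label{gineq}
0\le\partial_tg\le g*\sigma*g,\qquad\partial_t\tilde g\le\chi\tilde g+2\,\tilde g*\sigma*g .
\end{equation}

\begin{lemma}\label{neg}
On $[0,t_*)$, $\cN_2(g)\le C\chi^\iota$ and $\cN_4(\tilde g)\le C\chi^{1+5\iota}$, with $C$ absolute.
\end{lemma}

\noindent{\bf Proof.}
Let $s<t<t_*$ satisfy $\chi(t)\le L\chi(s)$. Integrating (\ref{beta}) gives
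$$p:=(t-s)\chi(s)\le\frac{1-1/L}{1-\eta}\le1-\frac1{2L}.$$
The series $\bar g_r=\sum_{n\ge0}(r-s)^n\,g_s*(\sigma*g_s)^{*n}$ therefore converges for $r\in[s,t]$, and it solves $\partial_r\bar g=\bar g*\sigma*\bar g$. Gronwall's inequality for the mass of $(g_r-\bar g_r)_+$ shows that
$$g_t\le\sum_{n\ge0}p^n\,g_s*\nu^{*n},\qquad\nu=\sigma*g_s/\chi(s).$$
As $|x|^{-2}$ is superharmonic and both $\sigma$ and $g_s$ are isotropic,
$$\chi(s)\int|x|^{-2}\nu(dx)\le\int\min\{|x|^{-2},2\}\,g_s(dx)\le2\cN_2(g_s).$$
Lemma \ref{iso} now gives $\cN_2(g_s*\nu^{*n})\le\chi(s)\cN_2(\nu^{*n})\le\frac4n\cN_2(g_s)$ for $n\ge1$. Summing,
$$\cN_2(g_t)\le\big(1+4\log(2L)\big)\cN_2(g_s)\le L^\iota\cN_2(g_s).$$
Iteration from $g_0=\delta_0$ proves that $\cN_2(g)\le(L\chi)^\iota$.

By (\ref{gineq}) and Lemma \ref{iso}(a),
$$M_3'\le3\chi M_3,\qquad\cN_2(\tilde g)'\le\chi\cN_2(\tilde g)+2M_3\cN_2(g),\qquad\cN_4(\tilde g)'\le\chi\cN_4(\tilde g)+2\cN_2(\tilde g)\cN_2(g).$$
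Three applications of (\ref{ode}) bound these quantities in turn by constant multiples of $\chi^{3+3\iota}$, $\chi^{2+4\iota}$ and $\chi^{1+5\iota}$. \qed

\subsection{Estimating the screening term}

Define
$$S(t)=\iiint f_t(dA)f_t(dA')f_t(dB)\int K(A,A',dz)\,\big(m(A)+m(A')\big)\,m(B)\,\Lambda(A,A'+z;B).$$
By symmetry, $m(A)+m(A')$ may be replaced by $2m(A)$. Apply (\ref{ghost}) to $K(A,A',dz)$ and Lemma \ref{kernel}(b) to $\Lambda$. Since $9\le d-2$, Lemma \ref{iso}(a) gives
$$S\le4\int(q*\sigma*\sigma)\,d(\tilde g*g*\tilde g)\le4\vartheta\,\cN_9(\tilde g*g*\tilde g)\le4\vartheta\,\cN_4(\tilde g)^2\cN_1(g).$$
Also $\cN_1(g)^2\le\chi\cN_2(g)$. By Lemma \ref{neg}, on $[0,t_*)$ and with $C$ absolute,
\begin{equation}\label{Sbd}
S\le C\vartheta\chi^{5/2+11\iota}\le C\vartheta\chi^{8/3}.
\end{equation}

\subsection{Using the estimates}

{\bf Proof of Proposition \ref{trans}.}

\noindent{\bf Step 1: a lower bound on $\beta$.}
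Regard $K(A,B)$ and $u(A,B)=K(A,B)-\beta mm'$ as the kernels of symmetric operators on $L^2(f_t)$. The function $m$ has squared norm $\chi$, and it is orthogonal to $um$ by the definition of $\beta$. When $A$ and $A'$ merge, the sum of $m(\cdot)K(\cdot,B)$ over clusters changes by
$$m(A')K(A,B)+m(A)K(A',B)-\big(m(A)+m(A')\big)\Lambda(A,A'+z;B).$$
Differentiating both factors $f_t$ in (\ref{beta}), we obtain
$$(\beta\chi^2)'=2\|Km\|^2-S=2\beta^2\chi^3+2\|um\|^2-S .$$
Since $(\chi^2)'=2\beta\chi^3$, this says that
\begin{equation}\label{key}
\chi^2\beta'=2\|um\|^2-S .
\end{equation}
By (\ref{Sbd}), $\beta\ge1-C\vartheta\int_1^\infty x^{-4/3}dx$ on $[0,t_*)$. If $\vartheta$ is less than a suitable absolute constant, the right side exceeds $1-\eta/2$. By continuity, $t_*=\zeta$. Now (\ref{beta}) gives $\zeta\le(1-\eta)^{-1}$. From here on, constants may depend on $d$ and $\alpha$.

\smallskip
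\noindent{\bf Step 2: the total rate.}
Let $V=\iint u^2ff$. As $\beta mm'$ is the orthogonal projection of $K$ on the multiples of $mm'$,
\begin{equation}\label{Vsmall}
V\le\iint(mm'-K)^2ff\le(1-\beta)\chi^2\le\eta\chi^2 .
\end{equation}
For the same reason, the variation of $\beta$ contributes nothing to $V'$. At a merger,
$$u(A\oplus_zA',B)=u(A,B)+u(A',B)-\Lambda .$$
Both $\Lambda$ and $|u(A,B)+u(A',B)|$ are at most $(m(A)+m(A'))m(B)$. Therefore
$$V'\le2\,\mathrm{Tr}(Ku^2)+3S=2\beta\|um\|^2+2\,\mathrm{Tr}(u^3)+3S .$$
In an orthonormal basis beginning with $m/\sqrt\chi$, the matrix of $u$ is symmetric and its first diagonal entry vanishes. Its first row and column thus show that $2\|um\|^2\le\chi V$. Also $|\mathrm{Tr}(u^3)|\le V^{3/2}$. Hence $V'\le(1+2\sqrt\eta)\chi V+C\chi^{8/3}$, and (\ref{ode}) yields
\begin{equation}\label{Vbd}
V\le C\chi^{5/3}.
\end{equation}
Returning to (\ref{key}), we find $|\beta'|\le C\chi^{2/3}$. So $\beta$ has a limit $\beta_*\ge1-\eta$, and $|\beta-\beta_*|\le C\chi^{-1/3}$. By the Cauchy--Schwarz inequality, $E_0\le C\chi^{11/6}$.

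\smallskip
\noindent{\bf Step 3: the location of the bond.}
Let $Q_j=\int|x|^jg_t(dx)$. By (\ref{gineq}) and isotropy,
\begin{equation}\label{Qineq}
Q_2'\le2\chi Q_2+\chi^2,\qquad Q_4'\le2\chi Q_4+C(Q_2+\chi)^2 .
\end{equation}
Thus
\begin{equation}\label{Qbd}
Q_2\le C\chi^{2+2\iota},\qquad Q_4\le C\chi^{3+4\iota}.
\end{equation}
For centred shapes, (\ref{ghost}) gives $|u_\xi-u_0|\le2|\xi|\sum_{a,b}(1+|a|+|b|)$. Moreover $m\sum_a|a|\le\sum_{a,a'}|a-a'|$, and $Q_1^2\le\chi Q_2$. At any time $s$, therefore,
\begin{equation}\label{early}
E_\xi(s)\le C\chi(s)^2\big(\chi(s)^{-1/6}+|\xi|\,\chi(s)^{1/2+\iota}\big).
\end{equation}

This is useful only while clusters are small compared with $1/|\xi|$, so we propagate it forward. The modulus $|u_\xi|$ is symmetric, and is unchanged by translating either argument. By Lemma \ref{kernel}(a),
$$|u_\xi(A\oplus_zA',B)|\le|u_\xi(A,B)|+|u_\xi(A',B)|+\Lambda(A,A'+z;B).$$
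The computation of Step 1, with $K\le mm'$, then gives $E_\xi'\le2\chi E_\xi+S$. Consequently, for $s\le t$,
$$E_\xi(t)\le\big(\chi(t)/\chi(s)\big)^{2+2\iota}\big(E_\xi(s)+C\chi(s)^{5/3}\big).$$
Choose $s$ with $\chi(s)=\chi(t)^{1/2}$ and use (\ref{early}). For $|\xi|\le\chi(t)^{-1/3}$ the result is $E_\xi(t)\le C\chi(t)^{2-1/12+2\iota}$, which is stronger than required. \qed

\section{The scaling limit of the clusters}\label{scal}

We keep the hypotheses of Theorem \ref{main}. For $\xi=(\xi_1,\dots,\xi_k)$ with $\sum\xi_i=0$, define
$$M_k(t;\xi)=\int\prod_{i=1}^k\hat A(\xi_i)\,f_t(dA),\qquad\Psi_k(s,\xi)=\sum_{\mathcal T_k}\prod_e\frac1{s+|\xi_e|^2/2}.$$
The first lemma fixes the units of mass and length. The second finds the limit in those units.

\begin{lemma}\label{units}
There are $w,v\in(0,\infty)$ such that $M_3/\chi^3\to w$ and $Q_2/(d\chi^2)\to v$ as $t\uparrow\zeta$. Also $Q_4\le C\chi^3$, and $M_k\le C_k\chi^{2k-3}$ for $k\ge2$.
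\end{lemma}

\begin{lemma}\label{trees}
Let $\ell=(v\chi(t))^{1/2}$. For every $k\ge2$ and $\xi$,
$$\lim_{t\uparrow\zeta}\frac{M_k(t;\xi/\ell)}{w^{k-2}\chi(t)^{2k-3}}=\Psi_k(1,\xi).$$
\end{lemma}

\noindent{\bf Proof of Lemma \ref{units}.}
Put $\rho=\chi M_4/M_3^2$. Since $M_3'=3\iint Km^2m'\,ff$, the Cauchy--Schwarz inequality gives
$$\big|(\log M_3)'-3\beta\chi\big|\le3(V\rho)^{1/2}.$$
Also $M_4'\le4\chi M_4+3M_3^2$. With (\ref{Vsmall}), it follows that
$$(\log\rho)'\le\chi\big(-1+3/\rho+6\eta+6\sqrt{\eta\rho}\,\big).$$
The right side is negative at $\rho=4$, and $\rho(0)=1$, so $\rho\le4$ throughout. By (\ref{Vbd}), the derivative of $\log(M_3/\chi^3)$ is $O(\chi^{5/6})$, which is integrable up to $\zeta$. This gives $w$. For $k\ge4$,
$$M_k'\le k\chi M_k+C_k\sum_{i=2}^{k-2}M_{i+1}M_{k-i+1}.$$
As $k(1+\iota)<2k-3$, the bound on $M_k$ follows from (\ref{ode}) by induction.

Next let $\gamma=\partial_tg$. For $|\xi|\le\chi^{-1/3}$, Proposition \ref{trans} gives
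$$\hat\gamma(\xi)=\iint\hat A(-\xi)\hat B(\xi)\int e^{i\xi\cdot z}K(A,B,dz)\,ff=\beta_*\hat g(\xi)^2+O(\chi^{2-1/15}).$$
Any isotropic finite measure $\mu$ satisfies
\begin{equation}\label{taylor}
\hat\mu(0)-\hat\mu(\xi)=\frac{|\xi|^2}{2d}\int|x|^2d\mu+O\Big(|\xi|^4\int|x|^4d\mu\Big).
\end{equation}
Apply this to $\gamma$ and to $g*g$. Their fourth moments are $O(\chi^{4+4\iota})$, by (\ref{gineq}) and (\ref{Qbd}). Taking $|\xi|^2=\chi^{-1-1/30}$, we obtain
$$Q_2'=2\beta_*\chi Q_2+O(\chi^{3-1/40}).$$
Together with $|\beta-\beta_*|\le C\chi^{-1/3}$, this gives $(Q_2/\chi^2)'=O(\chi^{1-1/40})$. Hence $Q_2/(d\chi^2)=v+O(\chi^{-1/40})$ for some $v\ge0$. On the other hand,
$$\chi^2\le\cN_2(g)\int[x]^2dg\le C\chi^\iota(\chi+Q_2).$$
As $\iota<1/40$, this excludes $v=0$. Finally, inserting $Q_2\le C\chi^2$ in (\ref{Qineq}) gives $Q_4\le C\chi^3$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{trees}.}
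For $I\subset\{1,\dots,k\}$, let $\xi^I$ be the list $(\xi_i)_{i\in I}$ with the extra entry $-\sum_{i\in I}\xi_i$. If $\sum|\xi_i|\le\chi^{-1/3}$, then (\ref{smol}) gives
\begin{equation}\label{hier}
\partial_tM_k(t;\xi)=\beta_*\sum_{\{I,J\}}M_{|I|+1}(t;\xi^I)M_{|J|+1}(t;\xi^J)+O(\chi^{2k-2-1/30}),
\end{equation}
where the sum is over unordered partitions into two nonempty sets. Indeed, with $\xi'=\sum_{j\in J}\xi_j$, the error from one partition is at most
$$\iint m^{|I|}(m')^{|J|}|u_{\xi'}|\,ff\le\big(2E_{\xi'}M_{2|I|}M_{2|J|}\big)^{1/2}.$$

Now fix $\xi$. For $1\le s\le\zeta/(\zeta-t)$, set
$$U^t_k(s,\xi)=\frac{M_k\big(\zeta-s(\zeta-t);\,\xi/\ell\big)}{w^{k-2}\chi(t)^{2k-3}}.$$
By part (i) of the theorem, $\chi(\zeta-s(\zeta-t))/\chi(t)\to1/s$. By Lemma \ref{units} and (\ref{hier}), the functions $U^t_k$ are bounded and equicontinuous on compact sets of $s$ as $t\uparrow\zeta$. Only finitely many lists of frequencies arise from $\xi$. Every joint subsequential limit satisfies, on $[1,\infty)$,
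\begin{equation}\label{limeq}
-\partial_sU_k(s,\xi)=\sum_{\{I,J\}}U_{|I|+1}(s,\xi^I)U_{|J|+1}(s,\xi^J),\qquad|U_k|\le C_ks^{3-2k}.
\end{equation}
The functions $\Psi_k$ satisfy (\ref{limeq}) too. Differentiation doubles the factor of one edge, and cutting that edge produces a pair of trees on the right side.

By (\ref{taylor}) and Lemma \ref{units}, $U_2=s^{-1}-\frac12|\xi_1|^2s^{-2}+O(s^{-3})$ as $s\to\infty$. Since $-\partial_sU_2=U_2^2$, it follows that $U_2=\Psi_2$. Let $k\ge3$, and suppose that $U_j=\Psi_j$ for $j<k$. Then $U_k-\Psi_k$ solves a homogeneous linear equation, whose solutions are the multiples of $\prod_i(s+|\xi_i|^2/2)^{-1}$. It is thus enough to check that $U_k-\Psi_k=o(s^{-k})$. For $k\ge4$ this follows from the bound in (\ref{limeq}). For $k=3$ we use
$$|M_3(t;\xi)-M_3|\le C|\xi|\int|x|\,d\tilde g\le C|\xi|(Q_2M_4)^{1/2}\le C|\xi|\chi^{7/2},$$
which gives $U_3=s^{-3}+O(s^{-7/2})$. \qed

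\medskip
\noindent{\bf Proof of Theorem \ref{main}(ii).}
Take $c=v^{1/2}w^{-1/4}$. Let $y=m(A)/(w\chi^2)$, and let $\nu_A$ be $\mu_A$ dilated by $y^{1/4}$. This is the empirical measure of the points $(a-a_0)/\ell$. After averaging over $a_0$, Lemma \ref{trees} reads
\begin{equation}\label{mom}
\E\Big[y^{k-2}\prod_{i<k}\hat\nu_A(\xi_i)\Big]\longrightarrow\Psi_k(1,\xi).
\end{equation}
The proposed limit has these moments. To see this, rescale $l$ by $Y^{1/2}$ in (\ref{ise}), and use
$$\int_0^\infty(2\pi y^3)^{-1/2}\,|l|\,e^{-|l|^2/2y-y/2}\,dy=e^{-|l|}.$$
The result is $\E\big[Y^{k-2}\prod_{i<k}\hat\cI(Y^{1/4}\xi_i)\big]=\Psi_k(1,\xi)$.

Taking $\xi=0$ in (\ref{mom}) shows that $y$ converges in law to $Y$. The measures $\nu_A$ are tight, since $\E\int|x|^2d\nu_A=Q_2/(\chi\ell^2)$ is bounded. Let $(Y,\nu)$ be a subsequential limit, and let $W=\prod_{i\le j}\hat\nu(\xi_i)$. Appending zero frequencies in (\ref{mom}) determines all moments of the complex measure $\E[WY^j;\,Y\in dy]$. This measure has exponential tails, so it is determined. As $Y>0$, so is $\E[W\mid Y]$. These products characterize the conditional law of $\nu$, which is therefore that of $\cI$ dilated by $Y^{1/4}$. \qed

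\medskip
\noindent{\bf Proof of Theorem \ref{main}(iii).}
Let $X_n(t)=\la m\min\{m,n\},f_t\ra$. A merger increases this test function by at most $2\min\{m,n\}\min\{m',n\}$, so $0\le X_n'\le X_n^2$. For $b>0$ and large $n$, define $t_{n,b}$ by $w\chi(t_{n,b})^2=n/b^2$. By (ii),
$$X_n(t_{n,b})/\chi(t_{n,b})\to\E\min\{1,b^2/Y\},$$
which is less than $1/4$ for a small fixed $b$. Since $\zeta-t\le2/\chi(t)$, integrating $X_n'\le X_n^2$ from $t_{n,b}$ gives $X_n\le\chi(t_{n,b})/2$. Thus
\begin{equation}\label{tail}
X_n(t)\le C\sqrt n\qquad\text{and}\qquad\la m\one\{m>n\},f_t\ra\le C/\sqrt n\qquad(t<\zeta).
\end{equation}
On each $\cS_n$, $f_t$ is Lipschitz in total variation, uniformly up to $\zeta$. With (\ref{tail}), this proves the first assertion.

Let $\psi$ be Lipschitz, with support in $[y_0,y_1]\subset(0,\infty)$. For $\sum\xi_i=0$, put
$$\phi(A)=m^{1-k}\psi(m/n)\prod_{i\le k}\hat A\big(\xi_i/(cn^{1/4})\big).$$
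Consider a merger of masses $m'\le m$. Each normalized transform $\hat A/m$ of the heavier cluster changes by at most $2m'/m$, and $|\phi|\le C\min\{m,n\}$ everywhere. The bracket in (\ref{smol}) is therefore at most $C\min\{m',n\}\one\{m\ge y_0n/2\}$ in modulus. By (\ref{tail}), $|\partial_t\la\phi,f_t\ra|\le C$, uniformly in $n$. It follows that
$$\sqrt n\,|\la\phi,f_\zeta-f_{t_{n,b}}\ra|\le C\sqrt n\,(\zeta-t_{n,b})\le Cb .$$
By (ii), as $n\to\infty$,
$$\sqrt n\,\la\phi,f_{t_{n,b}}\ra\to\frac1{\sqrt{2\pi w}}\int_0^\infty\psi(y)\,\E\prod_{i<k}\hat\cI(y^{1/4}\xi_i)\ y^{-3/2}e^{-b^2y/2}\,dy .$$
Letting $b\to0$, we find that $\sqrt n\la\phi,f_\zeta\ra$ converges to this integral with $b=0$. By (\ref{tail}) and approximation, we may then take $\psi$ to be any bounded continuous function times $\one_{(1,\infty)}$. The case $\xi=0$ gives the tail of the mass. The general case gives the convergence of the conditional Fourier moments, jointly with $m/n$, and hence the convergence in law. \qed

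\section{Deriving the kinetic equation}\label{deriv}

In this section $d\ge3$ and $\alpha$ are arbitrary. We fix $n$ and a time step $h\le1/n$, take $N$ large, and consider times $s,s+h$ in a bounded interval. The constants $C_n$ do not depend on $s$, $h$ or $N$. A \emph{small cluster} is a cluster at time $s$ of mass at most $n$. We identify clusters with sets of labels.

\subsection{Lemmas bounding collisions}

Give every set $J\subset\{1,\dots,N\}$ its own Brownian motion, whose increments move $J$ whenever it is a cluster. If $\alpha<\infty$, give every pair of balls its own Poisson clock. The \emph{$I$-system} is the process built from these data with only the balls of $I$ present. Systems of disjoint sets are independent, and each has a translation invariant law. The system of a disjoint union agrees with the systems of its parts until a bond forms between the parts.

Let $\tau_I$ be the time at which the $I$-system becomes a single cluster. For distinct small clusters, write $I\leftrightarrow J$ if $\tau_{I\cup J}\le s+h$. Let $p_u$ and $P_u$ be the transition density and semigroup of standard Brownian motion on $\T^d$. Let $H(x)$ be the probability that two independent such motions, started at displacement $x$, come within distance $\e$ by time $h$. Once they do so, they spend an expected time at least $\e^2/C$ within that distance by time $2h$. Hence
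\begin{equation}\label{H}
NH(x)\le C\e^{-d}\int_{|y|\le\e}G(x+y)\,dy,\qquad G=\int_0^{2h}p_{2u}\,du,\qquad\int G=2h .
\end{equation}

\begin{lemma}\label{cav}
\begin{enumerate}
\item[(a)] If $|I|\le2n$, then $\PP(\tau_I\le s+h)\le C_nN^{1-|I|}$ and $\PP(s<\tau_I\le s+h)\le C_nhN^{1-|I|}$.
\item[(b)] In any system, the probability that a given ball lies in a small cluster that forms a bond during $(s,s+h]$ is at most $C_nh$.
\item[(c)] The expected number of each of the following is at most $C_nNh^2$:
\begin{enumerate}
\item[(1)] small clusters whose next bond occurs by time $s+h$, with a ball of a small cluster that has already formed a bond since time $s$;
\item[(2)] pairs $I\leftrightarrow J$ for which $I\cup J$ is not a cluster at time $s+h$;
\item[(3)] triples of distinct small clusters with $I\leftrightarrow J$ and $I\leftrightarrow J'$.
\end{enumerate}
\item[(d)] If $x_i$ is the centre of ball $i$ at time $s$ and $r\ge\e$, then
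$$\frac1N\E\sum_{I\ \mathrm{small}}\ \sum_{i\in I,\,l\notin I}H(x_i-x_l)\one\{|x_i-x_l|\le r\}\le C_n\int_{|x|\le2r}G .$$
\end{enumerate}
\end{lemma}

Call a function $\phi$ on $\T^d\times\cS$ \emph{admissible} if it is continuous and $0\le\phi\le m\one\{m\le n\}$. Let $\phi_I$ be its value on the $I$-system at time $s+h$, when that system is a single cluster. The next lemma is proved in Section \ref{pot}.

\begin{lemma}\label{two}
Condition on the past at time $s$, and let $I,J$ be small clusters in states $(x,A)$ and $(y,B)$. Then $N\E[\phi_I;I\leftrightarrow J]\to\Gamma^-$ and $N\E[\phi_{I\cup J};I\leftrightarrow J]\to\Gamma^+$, where
\begin{align*}
\Gamma^-(x,A,y,B)&=\int_0^h\!\!\int_{\T^d}p_u(x'-x)p_u(x'-y)\,K(A,B)\,P_{h-u}\phi(x',A)\,dx'du,\\
\Gamma^+(x,A,y,B)&=\int_0^h\!\!\int_{\T^d}p_u(x'-x)p_u(x'-y)\int K(A,B,dz)\,P_{h-u}\phi(x',A\oplus_zB)\,dx'du .
\end{align*}
For each $r>0$, the convergence is uniform on $\{|x-y|\ge r\}$, and $\Gamma^\pm$ are continuous there.
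\end{lemma}

\noindent{\bf Proof of Lemma \ref{cav}.}
Consider finitely many systems of disjoint sets, and a stopping time $\tau$ for them that is unchanged when one of them is translated. Take a ball in that system and a ball in another. Given $\tau<\infty$, their displacement at time $\tau$ is uniform. By (\ref{H}),
\begin{equation}\label{star}
\PP\big(\tau<\infty,\ \text{the two balls touch during }[\tau,\tau+h]\big)\le\frac{Ch}N\,\PP(\tau<\infty).
\end{equation}
The same holds for any other fixed length of interval.

(a) We have $\PP(\tau_I=0)\le C_n\e^{d(|I|-1)}$. If $s<\tau_I\le s+h$, the last merger joins two sets $J,J'$ that partition $I$. Apply (\ref{star}) with $\tau=\max\{s,\tau_J,\tau_{J'}\}$, set to infinity if it exceeds $s+h$, and sum over partitions and pairs of balls. The same argument applies to the interval $(0,s+h]$. Both claims follow by induction on $|I|$.

(b) If the cluster is $I$, then $\tau_I\le s$, and the $I$-system touches the system of the remaining balls during $[s,s+h]$. This has probability at most $C_nh\,\PP(\tau_I\le s)$. Sum over the sets $I$ containing the given ball.

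(c) For (1), fix $I$ and a ball $l\notin I$. Let $\tau$ be the first time in $(s,s+h]$ at which the small cluster of $l$ forms a bond in the $I^c$-system. Set $\tau=\infty$ if there is no such time or if $\tau_I>s$. By independence and (b), $\PP(\tau<\infty)\le C_nhN^{1-|I|}$. Apply (\ref{star}), and sum over $I$ and $l$.

For (3), condition on $\tau_I,\tau_J,\tau_{J'}\le s$. By symmetry, suppose that after time $s$ the $I$-system touches the $J$-system first. Apply (\ref{star}) at time $s$, and again at the time of this contact, which is unchanged by translating the $J'$-system. The conditional probability is at most $C_n(h/N)^2$, and we sum using (a).

For (2), consider the first bond between $I\cup J$ and its complement. If it occurs after $\tau_{I\cup J}$, use the second bound of (a), and apply (\ref{star}) at time $\tau_{I\cup J}$ to each outside ball. If it occurs before, argue as for (3), with the complement of $I\cup J$ as the system touched first. In both cases the sum is at most $C_nNh^2$.

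(d) If $I$ is a small cluster, then $\tau_I\le s$, and the positions at time $s$ are those of the $I$- and $I^c$-systems. For those systems, $x_i-x_l$ is uniform given $\tau_I\le s$. Use (a) and (\ref{H}). \qed

\subsection{Comparison with the solution}

{\bf Proof of Theorem \ref{kin}.}
The comparison is one-sided, as in the uniqueness argument of \cite{No}. Let $F_t=dx\otimes f_t$, and measure the shortage of small clusters by
$$D_n(t)=\sup_{\Phi}\ \limsup_{N\to\infty}\ \E\max_{\phi\in\Phi}\la\phi,F_t-F^N_t\ra,$$
where $\Phi$ ranges over finite sets of admissible functions containing $0$. The expected fraction of initially overlapping balls is $O(\e^2)$, so $D_n(0)=0$. Fix $t<\zeta$. We shall show that, for $s+h\le t$,
\begin{equation}\label{gron}
D_n(s+h)\le(1+Ch)D_n(s)+Ch/n+C_nh^2,
\end{equation}
where $C$ may depend on $\chi(t)$ but not on $n$. Write $F=F_s$ and $F^N=F^N_s$.

\smallskip
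\noindent{\bf Step 1: selecting clusters.}
Take a finite continuous partition of unity $(\psi_j)$ on $\T^d\times\{m\le n\}$, of small mesh, with each $\psi_j$ supported on a single mass. Put $b_j=\min\{\la\psi_j,F\ra,\la\psi_j,F^N\ra\}$, and read $0/0$ as $0$. Declare the small clusters \emph{good} independently, with probabilities $\sum_jb_j\psi_j/\la\psi_j,F^N\ra$. Let $F^g$ be the part of $F^N$ due to good clusters, and let
$$F^*=\sum_j\frac{b_j}{\la\psi_j,F\ra}\,\psi_jF\le F,\qquad\mathcal D=\la m\one\{m\le n\},F-F^*\ra=\sum_j\la m\psi_j,F-F^N\ra_+ .$$
The last sum is a maximum over finitely many admissible functions, so $\limsup_N\E\mathcal D\le D_n(s)$.

Call a quantity \emph{negligible} if its mean modulus vanishes when we let $N\to\infty$ and then let the mesh tend to zero. The conditional mean of $F^g$ and the measure $F^*$ are both sums of pieces of mass $b_j$ carried by the supports of the $\psi_j$. By the law of large numbers, the bounded Lipschitz distance between $F^g$ and $F^*$ is negligible. Balls outside good clusters are called \emph{bad}. Up to a negligible error, their fraction is
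\begin{equation}\label{bad}
1-\la m,F^*\ra\le\mathcal D+\chi/n .
\end{equation}

\smallskip
\noindent{\bf Step 2: one time step.}
Let $\mathcal B$ be the total mass of the good clusters whose next bond occurs by time $s+h$ and is with a bad ball. Let $\mathcal R$ count the objects (1) and (2) of Lemma \ref{cav}(c). With sums over distinct good clusters, every admissible $\phi$ satisfies
\begin{equation}\label{count}
N\la\phi,F^N_{s+h}\ra\ge\sum_I\phi_I+\sum_{I\ne J}\Big(\frac12\phi_{I\cup J}-\phi_I\Big)\one\{I\leftrightarrow J\}-\mathcal B-n\mathcal R .
\end{equation}
Indeed, a good cluster $I$ that forms a bond is counted in $\mathcal B$ or in (1), or else satisfies $I\leftrightarrow J$ for some good $J$. Each pair $I\leftrightarrow J$ not counted in (2) gives its own new cluster.

Given the past and the selection, terms that involve disjoint sets of clusters are independent. By Lemma \ref{cav}(a) and (c)(3), the two sums in (\ref{count}) have expected conditional variance $O(N)$. After division by $N$, we may thus replace them by their conditional means. For pairs at distance more than $r$, we apply Lemma \ref{two} and then replace $F^g$ by $F^*$, using a continuous cutoff. The closer pairs contribute an amount that vanishes with $r$, by Lemma \ref{cav}(d) and the bounds $\Gamma^\pm\le C_nG(x-y)$ and $F^*\le F$. So the two sums, divided by $N$, differ negligibly from $\mathcal A(F^*)$, where
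$$\mathcal A(\nu)=\la P_h\phi,\nu\ra+\big\la\tfrac12\Gamma^+-\Gamma^-,\nu\otimes\nu\big\ra .$$

The conditional mean of $\mathcal B$ is at most $\sum_{I\text{ good}}|I|\sum_{i\in I}\sum_{l\text{ bad}}H(x_i-x_l)$. Remove close pairs in the same way, use (\ref{H}), and replace $F^g$ by $F^*$, uniformly in $x_l$. For every $y$,
$$\int m^2G(x-y)\,F^*(dx,dA)\le2h\chi .$$
By (\ref{bad}), $\E\mathcal B/N\le Ch(D_n(s)+1/n)$ in the limit. Also $\E\mathcal R/N\le C_nh^2$.

\smallskip
\noindent{\bf Step 3: closing the estimate.}
Integrating over $x$ and $y$ shows that $\mathcal A(F)=\la\phi,F_s\ra+h\,\partial_s\la\phi,F_s\ra$. The measure $mf_s$ is Lipschitz in total variation on $[0,t]$. Hence $|\mathcal A(F)-\la\phi,F_{s+h}\ra|\le C_nh^2$.

For $m(A)\le n$, let $\lambda=\int K(A,B)f_s(dB)$, so that $h\lambda\le1$. Integrating in the second cluster,
$$\int\Gamma^-dF=h\lambda P_h\phi,\qquad\int\Gamma^+dF\le h\int K(A,B)(m+m')f_s(dB)\le h\lambda m+h\chi m .$$
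Both integrals vanish if $m(A)>n$. Since $F^*\le F$ and $\Gamma^+$ is symmetric,
$$\mathcal A(F)-\mathcal A(F^*)\le\Big\la(1-h\lambda)P_h\phi+\int\Gamma^+dF,\ F-F^*\Big\ra\le(1+h\chi)\,\mathcal D .$$
Apart from negligible terms, none of these error bounds depends on $\phi$. This proves (\ref{gron}).

Iterating with $h=t/k$ and letting $k\to\infty$ gives $D_n(t)\le C/n$. But $D_n(t)$ is nondecreasing in $n$, so it vanishes for every $n$. By truncation, $\E\la\phi,F_t-F^N_t\ra_+\to0$ for all continuous $\phi$ with $0\le\phi\le m$. Apply this also to $m-\phi$. As $\la m,F^N_t\ra=\la m,F_t\ra=1$, the theorem follows for $t<\zeta$.

Finally, assume the hypotheses of Theorem \ref{main}, and let $s=\zeta-h$. By Lemma \ref{cav}(b) and the law of large numbers, $\la\phi,F^N_\zeta\ra\ge\la P_h\phi,F^N_s\ra$, up to a negligible error and an error of mean $C_nh$ that does not depend on the admissible $\phi$. The function $P_h\phi$ is admissible, and $f_\zeta-f_s$ has variation at most $C_nh$ on $\{m\le n\}$. Thus $D_n(\zeta)\le C_nh$ for every small $h$. Since $\la m,f_\zeta\ra=1$, we conclude as before. \qed

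\section{Potential theory}\label{pot}

We use two classical facts. The functions $|x|^{-j}$ and $[x]^{-j}$ are superharmonic for $0\le j\le d-2$. Also, Brownian motion from $x$ hits the sphere of radius $R<|x|$ about the origin with probability $(R/|x|)^{d-2}$, at a point whose law tends in total variation to the uniform law as $|x|\to\infty$. The second fact shows that
\begin{equation}\label{far}
|x|^{d-2}\,\PP_x(T<\infty,\ Z_T\in dz)\to e_{A,B}(dz)\qquad(|x|\to\infty)
\end{equation}
in total variation, uniformly over shapes of bounded mass.

\medskip
\noindent{\bf Proof of Lemma \ref{kernel}.}
(a) The statement about translations follows from (\ref{far}). For continuity, keep the path and the clocks fixed and move the traps. If $\alpha<\infty$, the clocks strike finitely often while $Z$ is in a bounded set, and almost surely never while $Z$ is on the boundary of a trap. If $\alpha=\infty$, then $Z$ almost surely enters the interior of a trap immediately after first touching it. In both cases $T$ is almost surely continuous in the positions of the traps.

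The first ring for $A\cup A'$ is the first ring for $A$ or the first ring for $A'$. This gives subadditivity. The same holds in the second argument, and (\ref{ghost}) follows.

(b) By inclusion and exclusion, $\kappa R^{2-d}\Lambda$ is the probability that both families of traps ring. On this event, the first ring of a trap in one family is followed or accompanied by a ring of a trap in the other. If their centres are $y$ and $y'$, the strong Markov property bounds the probability of this by $\kappa R^{2-d}(q*\sigma)(y-y')$. Sum over the pairs of traps and their two orders.

(c) The expected time that $Z$ spends in the unit ball is less than one. Hence $q\le\min\{1,\alpha\}[x]^{2-d}\le\alpha[x]^{-9}$. Convolution with $\sigma$ decreases a superharmonic function, so $\vartheta\le\alpha$.

If $\alpha=\infty$, then $\sigma$ is uniform on the unit sphere. Otherwise, by the symmetry of the Green function of the killed motion, its density on the unit ball is proportional to $1-q$. That function is radial and subharmonic, and hence nondecreasing in $|x|$. In either case $\sigma(|x|\le r)\le r^d$ for $r<1$. In particular $\int|x|^{-2}d\sigma\le d/(d-2)\le2$.

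Let $X,X'$ be independent with law $\sigma$. Then $(q*\sigma*\sigma)(x)\le\E[x+X+X']^{2-d}$. For $|x|\ge4$, this is at most $(|x|/2)^{2-d}\le2^{20-d}|x|^{-9}$. For $|x|\le4$, the cross terms in $|x+X+X'|^2$ have mean zero and variance $O(1/d)$, while $|X|$ and $|X'|$ tend to one in probability. So $|x+X+X'|^2\ge3/2$ with probability tending to one as $d\to\infty$, uniformly in $x$ and $\alpha$. Thus $\vartheta\to0$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{iso}.}
(a) Rotate two vectors $x$ and $y$ independently and uniformly. By superharmonicity, the mean of $[x+y]^{-i-j}$ is at most $\min\{[x]^{-i-j},[y]^{-i-j}\}\le[x]^{-i}[y]^{-j}$.

(b) Let $\omega$ be uniform on the unit sphere, with first coordinate $\omega_1$. The beta integral gives $\E(1+\omega_1)^{-1}=1+\frac1{d-3}$. Expanding in even powers, we deduce that $\E(1+\theta\omega_1)^{-1}\le1+\theta^2/8$ for $0\le\theta\le1$. Given $x\in\R^d$, $r>0$ and $b\ge0$, put $P=|x|^2+r^2+b$ and $\theta=2r|x|/P$. Then $\theta^2\le4r^2/P$, so
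$$\E\frac1{|x+r\omega|^2+b}\le\frac1P\Big(1+\frac{r^2}{2P}\Big)\le\frac1{|x|^2+b+r^2/2}.$$
Condition on the lengths $r_i=|X_i|$ and apply this $n$ times. The conditional mean of $|\sum X_i|^{-2}$ is then at most $2/\sum r_i^2\le2n^{-2}\sum r_i^{-2}$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{two}.}
Work first in $\R^d$. The displacement of the two centres has generator $\Delta$ and is independent of their midpoint. Let $\tau$ be the time at which it hits the ball of radius $R\e$. Then $\E e^{-\lambda\tau}=G_\lambda(|y-x|)/G_\lambda(R\e)$, where the resolvent kernel satisfies $G_\lambda(r)\sim r^{2-d}/((d-2)\omega_d)$ as $r\to0$. Therefore
$$N\,\PP(\tau\in du)\to\kappa^{-1}R^{d-2}p_{2u}(y-x)\,du$$
weakly. After $\tau$, rescale space by $\e$ and time by $\e^2$. By (\ref{far}), the rescaled displacement at the moment of bonding has the defective law $R^{2-d}(e_{A,B}+o(1))$, the error vanishing as $R\to\infty$. For fixed $R$, the delay between $\tau$ and the bond is $O(\e^2)$ in probability. Letting $\e\to0$ and then $R\to\infty$, we find that $N$ times the joint law of the bonding time and rescaled displacement tends to $p_{2u}(y-x)\,du\,K(A,B,dz)$.

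At the bonding time, the old and new centres are within $O(\e)$ of the midpoint. The density of the midpoint at $x'$, multiplied by $p_{2u}(y-x)$, is $p_u(x'-x)p_u(x'-y)$. The Markov property now gives both limits.

On the torus we sum over the lifts of $y$. Distant lifts are controlled by Gaussian decay, and the probability of approaching two different lifts is $O(N^{-2})$. The whole argument applies along convergent sequences of $(x,A,y,B)$, by Lemma \ref{kernel}(a). This gives uniformity and continuity. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{sharp}.}
Suppose that (i) and (ii) hold. By (i), the average of $\beta$ over $[t,\zeta)$ has a positive limit. We show that $\beta\to0$, which is a contradiction.

We have $\beta=\E[K(A,B)/(mm')]$, where $A$ and $B$ are independent with law $m^2f_t/\chi$. Along any sequence $t\uparrow\zeta$, realize the convergence in (ii) almost surely, with the roots at the origin. Then $mm'$ is of order $\chi^4$. There are compact sets $\Sigma,\Sigma'$, which are dilated supports of copies of $\cI$, such that for each $r>0$ all but $o(mm')$ of the traps lie within distance $r\chi^{1/2}$ of $\chi^{1/2}(\Sigma-\Sigma')$. Let $c_r$ be the Newtonian capacity of the closed $r$-neighbourhood of $\Sigma-\Sigma'$. By subadditivity in the traps,
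$$K(A,B)\le o(mm')+Cc_r\chi^{(d-2)/2}.$$
If $d\le9$, this is $o(mm')$.

For $d=10$, we use the result of Delmas \cite{De} that, when $d\ge5$, the volume of the $r$-neighbourhood of the support of $\cI$, divided by $r^{d-4}$, converges in probability to a finite limit as $r\to0$. Along a sequence of radii, $\Sigma$ and $\Sigma'$ are thus almost surely covered by $O(r^{-4})$ balls of radius $r$. Hence $\Sigma-\Sigma'$ has finite eight-dimensional Hausdorff measure, and so has zero capacity in $\R^{10}$. Then $c_r\to0$ as $r\to0$, and again $K(A,B)=o(mm')$. Since $K\le mm'$, bounded convergence gives $\beta\to0$. \qed

\end{document}
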